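\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ax}{\operatorname{Ax}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A countable group whose minimal flows are all mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct an infinite finitely generated group with property (T)
  such that all its minimal actions on compact spaces are
  topologically mixing and all its ergodic probability measure
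  preserving actions are mixing. In this nonamenable group the sets of
  measurable recurrence and the sets of topological recurrence
  coincide. This disproves a conjecture of Bergelson from 1996. It
  also gives an infinite discrete group with the Howe--Moore property,
  which answers a question going back to Schmidt. The proof
  reduces a dynamical problem to lower bounds on
  chromatic numbers of Cayley graphs. The graphs that witness these
  bounds are put into the group by small cancellation.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group. A set $R\subseteq G\setminus\{1\}$ is a
\textit{set of topological recurrence} if for every minimal action of
$G$ on a compact Hausdorff space (a \textit{minimal flow}) and every
nonempty open set $O$ there is $g\in R$ with $gO\cap O\neq\emptyset$.
It is a \textit{set of measurable recurrence} if for every probability
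measure preserving action of $G$ and every set $O$ of positive measure
there is $g\in R$ such that $gO\cap O$ has positive measure. These
notions are the dynamical counterparts of coloring theorems and of
density theorems in Ramsey theory. The relation between them depends
on the group, and the following is known.
\begin{itemize}
\item If $G$ is amenable, then measurable recurrence implies
  topological recurrence, since minimal flows carry invariant measures
  of full support.
\item The converse fails in $\Z$ (K\v{r}\'{\i}\v{z}, \cite{Kriz}) and
  in every infinite abelian group (Liu, Wu, Yang and Zhang,
  \cite{LWYZ}). Both proofs rest on the Borsuk--Ulam theorem.
\item If $G$ contains a nonabelian free group, then measurable
  recurrence does not imply topological recurrence. Indeed, the
  nontrivial powers of one free generator move an open subset of the
  boundary off itself, and this example can be co-induced to $G$.
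\end{itemize}
Bergelson \cite[p.~55]{Bergelson} conjectured that a group is amenable
if and only if each of its sets of measurable recurrence is a set of
topological recurrence. The conjecture was recently recalled by Kousek
and Saavedra-Araya \cite{KS}.

A flow is \textit{topologically mixing} if for any nonempty open sets
$O_0,O_1$ we have $O_0\cap gO_1\neq\emptyset$ for all but finitely
many $g$. A locally compact group has the \textit{Howe--Moore
  property} if the matrix coefficients of its unitary representations
without nonzero invariant vectors vanish at infinity. All ergodic
probability measure preserving actions of such a group are mixing.
Howe and Moore \cite{HM} proved this property for connected simple Lie
groups with finite center. The question whether an infinite discrete
group can have it goes back to Schmidt \cite{Schmidt} (see also
\cite{CCLTV}), and we know of no earlier example. We prove the
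following.

\begin{theorem}\label{main}
  There is an infinite finitely generated group $G$ with property (T)
  such that
  \begin{itemize}
  \item[(i)] every minimal $G$-flow is topologically mixing,
  \item[(ii)] $G$ has the Howe--Moore property.
  \end{itemize}
  Moreover, $G$ admits a nondiscrete Hausdorff group topology.
\end{theorem}

Infinite discrete groups with property (T) are not amenable, so the
next corollary refutes Bergelson's conjecture. It also shows that
K\v{r}\'{\i}\v{z}'s theorem does not extend to all countably infinite
groups.

\begin{corollary}\label{recurrence}
  Let $G$ be as in Theorem \ref{main}. For $R\subseteq
  G\setminus\{1\}$ the following are equivalent:
  \begin{itemize}
  \item $R$ is infinite,
  \item $R$ is a set of measurable recurrence,
  \item $R$ is a set of topological recurrence,
  \item the Cayley graph of $G$ with respect to $R$ has infinite
    chromatic number.
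  \end{itemize}
\end{corollary}

Recall that a topological group is \textit{extremely amenable} if all
its minimal continuous flows are singletons.

\begin{corollary}\label{extreme}
  Let $G$ be as in Theorem \ref{main}. Every nondiscrete Hausdorff
  group topology on $G$ is extremely amenable.
\end{corollary}

Sabok \cite[Section 2]{Sabok}
showed that extreme amenability of abelian $L_0$ groups amounts to
unboundedness of the chromatic numbers of certain Cayley graphs, so
that a statement about all flows is certified by finite graphs that
cannot be colored. He then found such graphs with the Borsuk--Ulam
theorem. We use a reduction of the same kind. Since we are free to
choose the group, we do not search for the graphs by topological
means. We impose them as relations, using Gromov's randomly labelled
graphs of large girth \cite{Gromov,AD}. That such relations also
control unitary representations was observed by Gromov and Silberman
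\cite{Gromov,Silberman}.

The difficulty is that every infinite set has to be handled. Gromov's
method applies only to sets of labels whose averaging operators have
small norm, and each new relation creates new sets over which we have
no such control. We therefore first treat sets of the form $UgU$,
where $U$ is fixed and $g$ is long. These turn out to be almost free
after any one step of the construction, uniformly in $g$. Relations on
these sets give the Howe--Moore property with a polynomial rate, and
this in turn makes every infinite set eligible for Gromov's method.

The scheme of passing to a limit of hyperbolic quotients, with control
of torsion and centralizers, is due to Olshanskii \cite{Olshanskii}.
The closest earlier result on representations of such limits that we
know is the construction of uniformly Kazhdan groups by Osin and
Sonkin \cite{OS}. The way we make $G$ topologizable is taken from
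Klyachko, Olshanskii and Osin \cite{KOO}.

Section \ref{sec:colorings} relates mixing to colorings of labelled
graphs. Section \ref{sec:quotients} contains the small cancellation
theory, and Section \ref{sec:random} constructs the graphs. The group
is built, and the bounds that imply Theorem \ref{main} are proved, in
Section \ref{sec:bounds}.

\section{Mixing and colorings}\label{sec:colorings}

We write $\mu_U$ for the uniform probability measure on a finite set
$U$. For a unitary representation $\pi$ we put
$\pi(\mu)=\sum_g\mu(g)\pi(g)$. The left regular representation is
denoted by $\lambda$.

\begin{definition}
  An \textit{alphabet} of size $M$ in a group $\Gamma$ is a family
  $A=(a_i)_{i\in I}$ of elements of $\Gamma$, with $|I|=M$ and
  repetitions allowed, together with a partition of $I$ into $q\geq1$
  \textit{classes} of equal size. We write $\mu_A$ for the law of
  $a_i$ when $i$ is uniform in $I$.

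  The alphabet is \textit{$\tau$-realized} if there are a finite
  bipartite graph with parts $V_0,V_1$ and edge set $E\neq\emptyset$,
  a labelling $i:E\to I$ and a map $x:V_0\cup V_1\to\Gamma$ such that
  \begin{itemize}
  \item[(R1)] $x(v)=x(u)a_{i(e)}$ for each edge $e$ from $u\in V_0$ to
    $v\in V_1$,
  \item[(R2)] the law of the label of a uniformly chosen edge is
    within $\tau$ of $\mu_I$ in $\ell^1$,
  \item[(R3)] $|e_J(P_0,P_1)-e(P_0,P_1)/q|\leq\tau|E|$ for each class
    $J$ and all $P_0\subseteq V_0$, $P_1\subseteq V_1$.
  \end{itemize}
  Here $e(P_0,P_1)$ counts the edges between $P_0$ and $P_1$, and
  $e_J(P_0,P_1)$ counts those with label in $J$.
\end{definition}

A $\tau$-realized alphabet stays $\tau$-realized in every quotient.
For finite nonempty $F,Q\subseteq\Gamma$ let $A(F,Q)$ be the alphabet
$(h_0gh_1^{-1})$ indexed by $(h_0,h_1,g)\in F\times F\times Q$, where
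the class of an index is determined by $(h_0,h_1)$. The first part of
the next lemma resembles Sabok's coloring argument.

\begin{lemma}\label{connection}
  \begin{itemize}
  \item[(i)] Suppose that $A(F,Q)$ is $\tau$-realized with
    $\tau<|F|^{-4}$. If $\Gamma$ acts on a nonempty set $X$ and
    $FO_0=FO_1=X$, then $O_0\cap gO_1\neq\emptyset$ for some $g\in Q$.
  \item[(ii)] Suppose that an alphabet with two classes is
    $\tau$-realized, and let $\mu_0,\mu_1$ be the laws of $a_i$ for
    $i$ uniform in each class. Then
    $\|\pi(\mu_0)-\pi(\mu_1)\|\leq34\tau$ for every unitary
    representation $\pi$.
  \end{itemize}
\end{lemma}
\begin{proof}
  (i) Fix $z\in X$ and color each $u\in V_k$ with some $h\in F$ such
  that $x(u)^{-1}z\in hO_k$. There are color classes $P_0\subseteq
  V_0$ and $P_1\subseteq V_1$, of colors $h_0$ and $h_1$, with
  $e(P_0,P_1)\geq|E|/|F|^2$. By (R3), some edge from $u\in P_0$ to
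  $v\in P_1$ has a label $(h_0,h_1,g)$. By (R1), the point
  $h_0^{-1}x(u)^{-1}z=gh_1^{-1}x(v)^{-1}z$ lies in $O_0\cap gO_1$.

  (ii) Let $\chi(e)=\pm1$ according to the class of $i(e)$. By (R3) we
  have $|\sum_{e=uv}\chi(e)s_us_v|\leq8\tau|E|$ for all signs
  $s_u,s_v$. By Grothendieck's inequality \cite{Pisier}, the bound
  $16\tau|E|$ holds when the products $s_us_v$ are replaced by real
  parts of inner products of unit vectors. Apply this to the vectors
  $\pi(x(u))\xi$ and $\pi(x(v))\eta$, where $\|\xi\|=\|\eta\|=1$. We
  get
  $$\Bigl|\frac1{|E|}\sum_e\chi(e)\,\mathrm{Re}
  \langle\pi(a_{i(e)})\eta,\xi\rangle\Bigr|\leq16\tau.$$
  By (R2), this average is within $\tau$ of
  $\frac12\mathrm{Re}\langle(\pi(\mu_0)-\pi(\mu_1))\eta,\xi\rangle$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{recurrence}]
  If $R$ is infinite, then it is topologically recurrent by Theorem
  \ref{main}(i). It is measurably recurrent by (ii), because the
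  measure of $gO\cap O$ tends to the squared norm of the projection of
  $1_O$ onto the invariant functions. If $R$ is finite, then the
  cylinder $\{\omega:\omega(1)=1,\ \omega|_R=0\}$ in a Bernoulli shift
  shows that $R$ is not measurably recurrent, and the Cayley graph has
  a finite proper coloring. Finally, suppose that the Cayley graph has
  a proper coloring with $k$ colors. Such colorings form a flow. In a
  minimal subflow, the colorings with a given value at $1$ form an
  open set disjoint from its translates by $R$. So $R$ is not
  topologically recurrent.
\end{proof}

\begin{proof}[Proof of Corollary \ref{extreme}]
  If a minimal continuous flow has two points, then there are nonempty
  open sets $O_0,O_1$ and a neighborhood $V$ of the identity with
  $O_0\cap VO_1=\emptyset$. Since $V$ is infinite, this contradicts
  Theorem \ref{main}(i).
\end{proof}

\section{Small cancellation quotients}\label{sec:quotients}

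Fix an infinite torsion-free hyperbolic group $\Gamma_0$ with property
(T), for instance a torsion-free cocompact lattice in
$\mathrm{Sp}(2,1)$ \cite{BHV}. Fix a finite symmetric generating set
$S\ni1$ of $\Gamma_0$. Let $\C$ be the class of infinite hyperbolic
quotients of $\Gamma_0$ which have no elements of order $2$ and in
which every nontrivial element of finite order has a finite
centralizer. We write $C(z)$ for the centralizer of $z$.

Let $\Gamma\in\C$ and fix a finite generating set $\Sigma$ of
$\Gamma$. We write $d$ for the word metric, $|x|=d(1,x)$, $B_r$ for
the ball of radius $r$ around $1$, and
$(x\mid y)=\frac12(|x|+|y|-d(x,y))$. Below, a parameter $T$ will tend
to infinity. The symbol $O(1)$ denotes a quantity bounded in terms of
data fixed before $T$, and \textit{near} means within distance $O(1)$.

We use the following standard facts \cite{BH,CDP,GH}.
\begin{itemize}
\item[(H1)] A path that is quasi-geodesic on a large enough scale is
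  globally quasi-geodesic. A quasi-geodesic is at bounded Hausdorff
  distance from any geodesic with the same endpoints.
\item[(H2)] Let $\pr_Y(x)$ be the set of points of a quasiconvex set
  $Y$ nearest to $x$. Then $\pr_Y$ increases distances by at most
  $O(1)$. If $\pr_Y(a)$ and $\pr_Y(b)$ are far apart, then a geodesic
  $[a,b]$ passes near both and stays near $Y$ in between. Hence, for
  quasiconvex $Y'$, the number $\diam\pr_Y(Y')$ is up to $O(1)$ the
  largest length of a geodesic that is near both $Y$ and $Y'$.
\item[(H3)] For $z\neq1$ put $\|z\|=\min_xd(x,zx)$. Let $\Ax(z)$ be a
  geodesic line joining the fixed points of $z$ if $z$ has infinite
  order, and a point where the minimum is attained otherwise. Then
  $d(x,zx)\geq2d(x,\Ax(z))-O(1)$ for all $x$. If $z$ has infinite
  order, then all its powers map $\Ax(z)$ near itself, preserving the
  direction, and $z$ moves its points forward by $\|z\|+O(1)$. The
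  constants do not depend on $z$.
\item[(H4)] Stabilizers of points of $\partial\Gamma$ are trivial or
  infinite cyclic, and so are centralizers of elements of infinite
  order. If $a$ has infinite order and $C(a)=\langle a\rangle$, then
  distinct left cosets of $\langle a\rangle$ have uniformly bounded
  projections onto each other.
\end{itemize}
In (H3) and (H4) we use that $\Gamma\in\C$. There are finitely many
conjugacy classes of elements of finite order, and a nontrivial one
moves only finitely many points by any given amount. In particular it
fixes no boundary point. So the stabilizers of boundary points, which
are virtually cyclic, are torsion-free. An element swapping the ends
of $\Ax(a)$ would have order $2$.

\begin{definition}
  A \textit{$(\sigma,T)$-system} is a $\Gamma$-set $\Y$ with finitely
  many orbits, together with the following equivariant data. Each
  $Y\in\Y$ is assigned a nonempty $\sigma$-quasiconvex subset of
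  $\Gamma$, also denoted by $Y$, and a normal subgroup $H_Y$ of its
  stabilizer $E_Y$ that has finitely many orbits on this subset. We
  require that
  \begin{itemize}
  \item[(S1)] $\diam\pr_Y(Y')\leq T/1000$ for distinct $Y,Y'\in\Y$,
  \item[(S2)] $d(y,hy)\geq T$ for $y\in Y$ and $h\in
    H_Y\setminus\{1\}$.
  \end{itemize}
  We write $N$ for the normal subgroup generated by all $H_Y$, and
  $\bar\Gamma=\Gamma/N$. Images in $\bar\Gamma$ are marked with a bar,
  and $\bar d(x,y)$ is the distance from $\bar x$ to $\bar y$.
\end{definition}

We need a Greendlinger lemma. Results of this kind for rotating
families appear in \cite{DGO,Dahmani}. We include a proof of the form
that we use.

\begin{lemma}\label{greendlinger}
  Fix $\sigma$ and let $T$ be large. For any $(\sigma,T)$-system,
  every geodesic joining two distinct points of an $N$-orbit contains
  a segment of length at least $0.9T$ which is near some $Y\in\Y$ and
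  whose endpoints are at $\bar d$-distance at most $0.1T$.
\end{lemma}
\begin{proof}
  Put $\Delta=T/1000$. Adjoin to $\Y$ the points of $\Gamma$, regarded
  as one-point spaces, and put
  $d_Y(X,Z)=\diam(\pr_Y(X)\cup\pr_Y(Z))$ for $X,Z\neq Y$. We use the
  following result of Bestvina, Bromberg, Fujiwara and Sisto
  \cite[Theorem 4.1]{BBFS}. Suppose that all projections have diameter
  at most $\theta$, that $d_Y(X,Z)>\theta$ implies
  $d_X(Y,Z)\leq\theta$, and that for fixed $X\neq Z$ only finitely many
  $Y$ have $d_Y(X,Z)>\theta$. Then there are $\Gamma$-invariant
  symmetric functions $d'_Y$ that satisfy the triangle inequality,
  with $|d'_Y-d_Y|\leq2\theta$ and $d'_Y(X,X)\leq11\theta$, such that
  \begin{equation}\label{strong}
    d'_Y(X,Z)>11\theta\ \Longrightarrow\
    d'_Z(X,W)=d'_Z(Y,W)\ \text{ for all }W\neq Z.
  \end{equation}
  The hypotheses hold with $\theta=3\Delta$. Indeed, if
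  $d_Y(X,Z)>3\Delta$, then by (S1) and (H2) every geodesic from $Z$ to
  $X$ passes near $Y$. Taking a geodesic from some $z\in Z$ to
  $\pr_X(z)$, we get $d_X(Y,Z)\leq2\Delta+O(1)$. Finiteness follows
  because only finitely many members of $\Y$ meet a given ball. Put
  $\theta'=33\Delta$.

  Call the nontrivial elements of the groups $H_Y$ \textit{rotations}.
  For $a,b$ in one $N$-orbit let $\rho(a,b)$ be the least number of
  rotations whose product sends $b$ to $a$. This is a
  $\Gamma$-invariant metric on each orbit. Call a pair $(Y,h)$ with
  $1\neq h\in H_Y$ \textit{useful} for $(a,b)$ if
  $\rho(a,hb)=\rho(a,b)-1$. We show by induction on $\rho(a,b)\geq1$
  that some useful pair has $d'_Y(a,hb)\leq\theta'$. Suppose that this
  fails for $(a,b)$.

  Let $(Y_0,h_0)$ be any useful pair and put $b'=h_0b$. Then
  $d'_{Y_0}(a,b')>\theta'$, so $b'\neq a$. By induction there is a
  pair $(Y,h)$ useful for $(a,b')$ with $d'_Y(a,hb')\leq\theta'$. We
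  have $Y\neq Y_0$, as otherwise $hh_0\in H_{Y_0}$ would decrease
  $\rho(a,b)$ by two. By (S2),
  $$d'_Y(a,b')\geq d'_Y(b',hb')-\theta'\geq T-39\Delta>2\theta'.$$
  Hence $d'_Y(a,Y_0)>\theta'$ or $d'_Y(b',Y_0)>\theta'$.

  Assume the former. By (\ref{strong}),
  $d'_{Y_0}(a,\cdot)=d'_{Y_0}(Y,\cdot)$. So $d'_{Y_0}(b',Y)>\theta'$,
  and (\ref{strong}) gives $d'_Y(b',\cdot)=d'_Y(Y_0,\cdot)$. Thus
  $$d'_Y(h^{-1}a,Y_0)\leq\theta'\quad\text{and}\quad
  d'_Y(a,Y_0)\geq T-39\Delta.$$
  The pair $(Y,h)$ is useful for $(a,b)$, since
  $\rho(a,hb)\leq\rho(a,hb')+1$. If $d'_{Y_0}(a,b)>\theta'$, then the
  same reasoning gives $d'_Y(b,\cdot)=d'_Y(Y_0,\cdot)$, and so
  $d'_Y(a,hb)\leq\theta'$, contrary to our assumption. We conclude
  that $d'_{Y_0}(a,b)\leq\theta'$ and that some useful pair
  $(Y_1,h_1)$ with $Y_1\neq Y_0$ has $d'_{Y_1}(a,Y_0)\geq T-39\Delta$.
  The other case reduces to this one on translating by $h_0^{-1}$,
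  exchanging $a$ and $b$, and inverting the rotations. It gives the
  same conclusion with $b$ in place of $a$.

  As $(Y_0,h_0)$ was an arbitrary useful pair, we also have
  $d'_{Y_1}(a,b)\leq\theta'$. So $d'_{Y_1}(a,Y_0)\geq T-72\Delta$ in
  both cases. By (H2), this implies $d(a,Y_1)<d(a,Y_0)$. Choosing
  $(Y_0,h_0)$ with $d(a,Y_0)$ minimal gives a contradiction, and
  completes the induction.

  Now take $(Y,h)$ with $d'_Y(a,hb)\leq\theta'$, and take
  $y_0\in\pr_Y(a)$ and $y_1\in\pr_Y(b)$. Then
  $d(y_0,hy_1)\leq39\Delta$. So $\bar d(y_0,y_1)\leq39\Delta$ and
  $d(y_0,y_1)\geq T-39\Delta$. The lemma follows from (H2).
\end{proof}

In particular, $N$ has no nontrivial elements of length less than
$0.9T$. We need two further properties of our systems.

\begin{definition}
  A collection $\R$ of systems, with common $\Sigma$ and $\sigma$, is
  \textit{flexible} if the following holds for every $r$ and all
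  sufficiently large integers $t$. Given a nonnegative
  $\varphi\in\ell^2(\Gamma)$ that decays exponentially in $|x|$, there
  are $(\sigma,T)$-systems in $\R$ with arbitrarily large $T$ such
  that
  \begin{itemize}
  \item[(F1)] if $|x|=t$, $|w|\leq r$, and both $x$ and $wx$ are
    within $r$ of some $Y\in\Y$, then $d(x,wx)<2t-r$,
  \item[(F2)] $\sum_{x\in Z}\varphi(x)<1$, where $Z$ is the set of all
    $y^{-1}y'$ with $y,y'\in Y\in\Y$ and $T/10\leq d(y,y')\leq T/2$.
  \end{itemize}
\end{definition}

Let $a$ have infinite order and $C(a)=\langle a\rangle$. For an odd
prime $p$, the \textit{power system} of $a$ consists of the cosets
$Y=g\langle a\rangle$ with $H_Y=g\langle a^p\rangle g^{-1}$ and
$T=\min_{k\neq0}|a^{kp}|$. For large $p$ it satisfies (S1) and (S2),
by (H4).

\begin{lemma}\label{power}
  The power systems of $a$ form a flexible collection.
\end{lemma}
\begin{proof}
  (F2) holds for large $p$ because $\sum_k\varphi(a^k)$ converges. If
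  (F1) fails, then $(x\mid wx)\leq r$, so $1$ is near $Y$, with a
  constant independent of $t$. Then $1$ and $x$ are near both $Y$ and
  $w^{-1}Y$. For large $t$ this forces $w\in E_Y$, by (H4). An element
  of $E_Y$ moves all points of $Y$ by the same amount. So $d(x,wx)$ is
  bounded independently of $t$, a contradiction.
\end{proof}

A \textit{word} of length $n\geq1$ over an alphabet $A$ of size $M$ is
a string $i_1^{s_1}\dots i_n^{s_n}$ in which $i_k\in I$ and the signs
$s_k=\pm1$ alternate. Its \textit{value} is $a_{i_1}^{s_1}\cdots
a_{i_n}^{s_n}$.

\begin{definition}
  Let $0<c<1$, and give a word of length $n$ the \textit{weight}
  $M^{-(1-c/10)n}$. The alphabet $A$ is \textit{$c$-thin} if there is
  a set of \textit{forbidden} words, of total weight less than $1$,
  with the following property. Call a word \textit{allowed} if it has
  no forbidden subword. Then for all $n$ and $x$, at most
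  $2M^{(1-c)n}$ allowed words of length $n$ have value $x$.
\end{definition}

If $\|\lambda(\mu_A)\|\leq M^{-c}$, then $A$ is $c$-thin with no
forbidden words. The same then holds for any lift of $A$ to a group
that maps onto $\Gamma$.

Call a finite set $U$ \textit{scattered} if $u^{-1}u'$ and $u^{-1}u''$
do not commute whenever $u,u',u''\in U$ are distinct. If $U$ is
scattered, then so is $U^{-1}$. The next proposition describes one
step of the construction. It is important that $K$ is chosen before
the alphabets.

\begin{proposition}\label{step}
  Let $\Gamma\in\C$ and let $\R$ be a flexible collection, consisting
  either of the power systems of some $a$ or of systems in which
  $E_Y=H_Y$ for all $Y$. Let $\U$ be a finite family of scattered
  subsets of $\Gamma$. There is a finite set $K\subseteq\Gamma$ with
  the following property. Given a finite set $\Phi\subseteq\Gamma$ and
  finitely many alphabets in $\Gamma$, each $c$-thin for its own $c$,
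  there is a system in $\R$ such that
  \begin{itemize}
  \item[(a)] $\bar\Gamma\in\C$ and the quotient map is injective on
    $\Phi$,
  \item[(b)] if $z\neq1$ has finite order, then $C(\bar z)$ is the
    image of $C(z)$,
  \item[(c)] in $\bar\Gamma$ we have
    $\|\lambda(\mu_U)\lambda(\bar g)\lambda(\mu_U)\|\leq8|U|^{-1/2}$
    for all $U\in\U$ and all $\bar g\notin\bar K$,
  \item[(d)] each of the given alphabets is $c$-thin in $\bar\Gamma$,
    with the same $c$.
  \end{itemize}
\end{proposition}
\begin{proof}
  Let $\Omega_0$ consist of a representative of each conjugacy class
  of nontrivial elements of finite order, together with $a$ in the
  case of power systems. Let $\Omega$ be a finite symmetric set that
  contains $\Omega_0$, two noncommuting elements, and the sets
  $U^{-1}U$ and $UU^{-1}$ for $U\in\U$. Say that $w$ is
  \textit{critical} for $g$ if $(g\mid wg)>r_1$. We choose $r_1$ so
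  large that $\Omega\subseteq B_{r_1}$ and
  \begin{itemize}
  \item[($\alpha$)] for each $g$, the elements of $\Omega$ that are
    critical for $g$ commute,
  \item[($\beta$)] if $z\in\Omega_0$ and $g$ is shortest in $C(z)g$,
    then $z$ is not critical for $g$.
  \end{itemize}
  If ($\alpha$) failed for all $r_1$, then by compactness two
  noncommuting elements would fix a boundary point, contrary to (H4).
  For ($\beta$), let $x\in[1,g]$ with $|x|\leq(g\mid zg)$. Then
  $|x^{-1}zx|$ is bounded, so $x$ is at bounded distance from $C(z)$.
  This distance equals $|x|$, by the choice of $g$.

  Call $g$ \textit{minimal} if $|g|=\bar d(1,g)$.

  \begin{claim}
    There is $r$ such that for all large $t$ the following holds in
    every system that satisfies (F1) and has $T$ large enough. Let $g$
    be minimal with $|g|\geq t$, and let $w_1,\dots,w_{2n}\in\Omega$.
    Suppose that $w_i$ is not critical for $g$ when $i$ is odd, and is
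    not critical for $g^{-1}$ when $i<2n$ is even. Then
    $$g^{-1}w_1gw_2g^{-1}w_3\cdots g^{-1}w_{2n-1}gw_{2n}\notin N.$$
  \end{claim}
  \begin{proof}
    Represent this product by a broken geodesic with long segments
    labelled $g^{\pm1}$ and short segments labelled $w_i$. For large
    $t$, by (H1), it is a quasi-geodesic with constants independent of
    $t$, and its endpoints are distinct. Suppose that the product lies
    in $N$. By Lemma \ref{greendlinger}, it has a subpath $p$ within
    distance $r$ of some $Y$, whose endpoints are at $d$-distance at
    least $0.9T-O(1)$ and at $\bar d$-distance at most $0.1T+O(1)$.
    Here $r\geq3r_1$ is a constant independent of $t$ and $T$.

    Suppose that $p$ extends for length $t$ on both sides of a short
    segment $w_i$. After a translation, $x$ and $w_ix$ are within $r$
    of a member of $\Y$, where $x$ is the initial part of length $t$
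    of $g$ or of $g^{-1}$. As $w_i$ is not critical, we have
    $d(x,w_ix)\geq2t-3r_1$. This contradicts (F1). So, after removing
    at most $t+r_1$ from each end, $p$ lies in one long segment. But
    $d$ and $\bar d$ agree on such a segment, as $g$ is minimal. For
    large $T$ this is a contradiction.
  \end{proof}

  Fix such $r$ and $t$, with $t$ also large enough for flexibility,
  and put $K=B_t$. Take a system in $\R$ with large $T$ that satisfies
  (F1), and (F2) for a function $\varphi$ to be defined in the proof
  of (d) from the given alphabets.

  (c) Let $g$ be a minimal lift of $\bar g\notin\bar K$. Join distinct
  $u,u'\in U$ if $u^{-1}u'$ or its inverse is critical for $g$. By
  ($\alpha$) and scatteredness, each $u$ has at most one neighbor. So
  $U$ splits into two independent sets. In the same way, $U$ splits
  into two sets in each of which no $vv'^{-1}$ with $v\neq v'$ is
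  critical for $g^{-1}$. Each of the four resulting product sets in
  $U\times U$ is a disjoint union of at most $|U|$ partial matchings
  $\{(u_i,v_i)\}$. For such a matching put $x_i=\bar u_i\bar g\bar
  v_i$. By the Claim, $x_{i_1}^{-1}x_{i_2}\cdots
  x_{i_{2n-1}}^{-1}x_{i_{2n}}\neq1$ whenever consecutive indices are
  distinct. For $k$ elements with this property one has
  $\|\sum_i\lambda(x_i)\|\leq2\sqrt k$, by a theorem of Akemann and
  Ostrand \cite{AO}. Summing over the at most $4|U|$ matchings gives
  (c).

  (b) We prove that $C(\bar z)$ is the image of $C(z)$ for every
  $z\in\Omega_0$. Given an element of $C(\bar z)$ with a lift $g'$,
  let $g$ be a shortest element of $C(z)g'N$. Then $g$ is minimal,
  $g^{-1}zgz^{-1}\in N$, and ($\beta$) applies. By the Claim, $|g|<t$.
  As $N$ has no short nontrivial elements, $g\in C(z)$.

  (a) Injectivity on $\Phi$ holds for large $T$. Any $g$ of length $t$
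  is minimal. By ($\alpha$) there are $w_1,w_2\in\Omega$ that are not
  critical for $g$ and $g^{-1}$ respectively. By the Claim,
  $g^{-1}w_1gw_2$ has infinite order in $\bar\Gamma$. So $\bar\Gamma$
  is infinite.

  The images of the sets $Y$ in $\bar\Gamma$ have diameter bounded by
  some $L$. Let $k$ be much larger than $L$ and $T$. Suppose that a
  nontrivial loop in the Cayley graph of $\bar\Gamma$ is a $k$-local
  geodesic. It lifts to a $k$-local geodesic in $\Gamma$, which by
  (H1) has distinct endpoints and is near the geodesic joining them.
  Lemma \ref{greendlinger} gives a subpath near some $Y$ that is not
  geodesic in $\bar\Gamma$. So this subpath is longer than $k$. But
  then its initial part of length $k$ has endpoints at $\bar
  d$-distance at most $L+O(1)<k$, a contradiction. Hence $\bar\Gamma$
  has a Dehn presentation and is hyperbolic.

  Now take a nontrivial conjugacy class of elements of finite order in
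  $\bar\Gamma$, and let $x$ be a shortest lift of one of its elements.
  Then $\|x\|=|x|$. Suppose that $x$ has infinite order. Apply Lemma
  \ref{greendlinger} to a point of $\Ax(x)$ and its image under a
  positive power of $x$ that lies in $N$. We get a forward segment
  $[y_0,y_1]$ of $\Ax(x)$, of length $l\geq0.9T-O(1)$, which is near
  some $Y$ and has $\bar d(y_0,y_1)\leq0.1T+O(1)$. If $|x|>l-T/500$,
  then by (H3)
  $$\bar d(y_0,xy_0)\leq0.1T+\bigl||x|-l\bigr|+O(1)<|x|,$$
  contrary to the choice of $x$. So $|x|\leq l-T/500$. Then a segment
  of length $T/500-O(1)$ is near both $Y$ and $xY$, and (S1) gives
  $x\in E_Y$. Since $\bar x\neq1$, we are in the case of a power
  system, and $\bar x$ is conjugate to a generator of the group
  $\langle\bar a\rangle$ of order $p$.

  Thus each nontrivial element of finite order in $\bar\Gamma$
  generates the same subgroup as a conjugate of some $\bar z$ with
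  $z\in\Omega_0$. Its order is odd, and its centralizer is finite by
  the proof of (b).

  (d) We treat one alphabet. For several, add the corresponding
  functions $\varphi$. Let the forbidden words have total weight
  $1-2\eta$. Choose $\kappa>0$ with $|B_{\kappa n}|\leq M^{cn/2}$ for
  all $n$. Forbid in addition the allowed words of length $n\geq n_0$
  whose value lies in $B_{\kappa n}$. Their weight is at most
  $\sum_{n\geq n_0}2M^{-0.4cn}$, which is less than $\eta$ for large
  $n_0$. Now the values of the initial parts of any allowed word form
  a quasi-geodesic, with uniform constants.

  Let $\varphi_0(x)$ be the total weight of the allowed words with
  value $x$. The words of length $n$ contribute a function that is at
  most $2M^{-0.9cn}$, has $\ell^1$ norm at most $2M^{0.1cn}$, and is
  supported in a ball of radius $O(n)$. So $\varphi_0$ lies in
  $\ell^2$ and decays exponentially. For a large constant $r_2$ put
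  $$\varphi(x)=\eta^{-1}\sum_{b,b'\in B_{r_2}}\varphi_0(bxb').$$
  Forbid also the allowed words with value in $B_{r_2}ZB_{r_2}$. By
  (F2), their weight is less than $\eta$.

  It remains to check that two allowed words with the same value in
  $\bar\Gamma$ have the same value in $\Gamma$. Suppose that their
  values are $x\neq x'$. By Lemma \ref{greendlinger} and thinness of
  triangles, one of $[1,x]$ and $[1,x']$ contains a segment of length
  $T/4$ near some $Y$. By (H1), the corresponding word has a subword
  with value in $B_{r_2}ZB_{r_2}$, provided $r_2$ was chosen large
  enough in terms of $\sigma$ and the quasi-geodesic constants. This
  is a contradiction.
\end{proof}

\section{Random labellings}\label{sec:random}

We now show that thin alphabets can be realized in suitable quotients.
For $0<c<1$ put $\gamma(c)=c^2/10^9$.

\begin{lemma}\label{random}
  For every $0<c<1$ there is $M_0(c)$ with the following property. Let
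  $\Gamma\in\C$ and let $A$ be a $c$-thin alphabet in $\Gamma$ of size
  $M\geq M_0(c)$. Then there is a flexible collection of systems with
  $E_Y=H_Y$ such that $A$ is $M^{-\gamma(c)}$-realized in each of the
  corresponding quotients.
\end{lemma}
\begin{proof}
  Let $\Sigma$ consist of the image of $S$ and the elements
  $a_i^{\pm1}$. Put $\gamma=\gamma(c)$, $D=\lceil16M^{2\gamma}\rceil$
  and $\kappa=c/4$. For large $M$ we have $D\leq M^{3\gamma}$ and
  $|B_{\kappa n}|\leq M^{cn/2}$ for all $n$. The hyperbolicity
  constant depends on $\Gamma$ and $A$, but it will not affect $M_0$.

  By a theorem of Erd\H os and Sachs \cite{ES}, for every large $\ell$
  there is a $D$-regular graph of girth at least $\ell$ on at most
  $D^\ell$ vertices. Let $\Theta_0$ be its bipartite double cover,
  with vertex set $V=V_0\cup V_1$ and edge set $E$. Label the edges
  independently and uniformly with elements of $I$. Put $T=\kappa\ell/3$.
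  We let $\ell\to\infty$.

  A \textit{path} is a directed path without backtracking. It spells a
  word, in which an edge has exponent $1$ if it is traversed from
  $V_0$ to $V_1$, and $-1$ otherwise. So we may speak of the value of
  a path and of allowed paths. A path $p$ of length $n<\ell$ has
  distinct edges. Hence, for each $x$, and even conditionally on the
  labels of all edges outside $p$,
  \begin{equation}\label{probability}
    \mathbb{P}(p\text{ is allowed and has value }x)\leq2M^{-cn}.
  \end{equation}
  Call two paths \textit{$\rho$-twins} if they have no common edge and
  their values $x,x'$ satisfy $x\in B_\rho x'B_\rho$.

  \medskip\noindent\textit{Deleting edges.} Let $r$ be given, and let
  $\rho$ be a constant depending on $r$, to be fixed in the proof of
  (F1). Delete all edges that lie on a path of length $n<\ell$ of one
  of the following types:
  \begin{itemize}
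  \item[(1)] it spells a forbidden word,
  \item[(2)] it is allowed and its value has length less than $\kappa
    n$,
  \item[(3)] $n\geq t$, and it is of the form $p_1^{-1}p_2$, where
    $p_1$ and $p_2$ are allowed $\rho$-twins.
  \end{itemize}
  At most $(2D)^n$ paths of length $n$ pass through a given edge. So
  the probability that this edge lies on a path of type (1) is at most
  $2DM^{-c/10}$, by the bound on the weight of the forbidden words. By
  (\ref{probability}), the corresponding probabilities for types (2)
  and (3) are at most
  $$\sum_{n\geq1}2(2D)^nM^{-cn/2}\quad\text{and}\quad
  \sum_{n\geq t}2n(2D)^n|B_\rho|^2M^{-cn/2}.$$
  For type (3) we applied (\ref{probability}) to the longer twin. The
  first two bounds are less than $1/(30D)$ when $M\geq M_0(c)$, and
  the third is when $t$ is also large. So with probability at least
  $0.9$ we delete at most $|E|/D$ edges. Let $\Theta$ be the remaining
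  graph.

  \medskip\noindent\textit{The system.} A path in $\Theta$ of length
  $n<\ell$ is allowed and has a value of length between $\kappa n$ and
  $n$. By (H1) there is $\sigma$, independent of $r$, $t$ and $\ell$,
  such that for large $\ell$ the trace in $\Gamma$ of any path in
  $\Theta$ is within Hausdorff distance $\sigma$ of any geodesic with
  the same endpoints. In particular, a path of length at least
  $\ell/2$ has a value of length at least $\kappa\ell/2-2\sigma>T$. It
  follows that a path whose value has length at most $T/2$ has length
  at most $\ell/6$.

  Let $\hat\Theta$ be the graph on $V\times\Gamma$ in which $(u,x)$ is
  joined to $(v,xa_{i(e)})$ for every edge $e$ of $\Theta$ from $u\in
  V_0$ to $v\in V_1$. The group $\Gamma$ acts freely on $\hat\Theta$
  with quotient $\Theta$. Let $\Y$ be the set of components of
  $\hat\Theta$. Assign to each component its projection to $\Gamma$,
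  which is $\sigma$-quasiconvex, and put $H_Y=E_Y$. Nontrivial closed
  paths have length at least $\ell$, so (S2) holds. Their values lie
  in $N$, so there is a map $x:V\to\bar\Gamma$ satisfying (R1) on
  $\Theta$.

  \medskip\noindent\textit{Condition (S1).} For any fixed $\rho_0$,
  the expected number of pairs of allowed $\rho_0$-twins, the longer
  of which has length between $c\ell/10^7$ and $\ell/2$, is at most
  $$4D^{2\ell}\sum_{n\geq c\ell/10^7}2nD^{2n}|B_{\rho_0}|^2M^{-cn}.$$
  This tends to $0$, since $D\leq M^{3\gamma}$. We show that a failure
  of (S1) produces such a pair, with $\rho_0=O(1)$.

  If (S1) fails for $Y\neq Y'$, then some geodesic $J_0$ of length
  $L=\lfloor T/2000\rfloor$ is near both. It is followed by a path in
  $Y$ and by a path in $Y'$. Let $p$ and $p'$ be their images in
  $\Theta$. These have length at most $\ell/6$, so their union
  contains no cycle, and their common edges form a subpath $s$,
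  possibly empty. If the value of $s$ has length at most $L/2$, then
  one of the parts of $p$ outside $s$ has a value of length at least
  $L/4-O(1)$. This part is a twin of the subpath of $p'$ that follows
  the same part of $J_0$.

  Otherwise, let $z\in\Gamma$ carry the lift of $s$ in $Y$ to its lift
  in $Y'$. Then $z\neq1$, and $z$ maps a segment $J\subseteq J_0$ of
  length at least $L/2-O(1)$ near $J_0$. We find two segments of $J_0$
  of length $L/100$, at distance at least $L/50$ from each other, one
  of which is mapped near the other by a power of $z$. If $z$ moves an
  endpoint of $J$ by more than $L/20$, take the segment of $J$ at that
  endpoint, and use $z$ itself. If not, then by (H3) the element $z$
  has infinite order, $\|z\|\leq L/20$, and a segment $J'\subseteq J$
  of length $0.4L$ is near $\Ax(z)$. Some power of $z$ then moves the
  initial point of $J'$ along $J'$ by a distance between $L/20$ and
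  $L/9$, and we take the initial segment of $J'$. In both cases, the
  subpaths of $p$ that follow the two segments are twins. All the
  twins found have length at least $L/100-O(1)\geq c\ell/10^7$.

  \medskip\noindent\textit{Conditions (F1) and (F2).} Suppose that
  (F1) fails for $x$, $w$ and $Y$. Take a path in $Y$ from a point
  within $r$ of $x$ to a point within $r$ of $wx$. Its length is at
  least $t$ and less than $\ell$, if $t$ and then $\ell$ are large.
  Since $(x\mid wx)\leq r$, it passes near $1$, with a constant that
  depends on $r$ but not on $t$. Cutting it there, we get two paths
  whose values both agree with $x$ up to bounded factors on each side.
  For a suitable $\rho=\rho(r)$ the path is therefore of type (3),
  which is impossible in $\Theta$.

  Each element of $Z$ is the value of an allowed path of length
  between $T/10$ and $\ell/2$. By (\ref{probability}) and the
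  Cauchy--Schwarz inequality,
  $$\mathbb{E}\sum_{x\in Z}\varphi(x)\leq
  2D^\ell\sum_{n\geq T/10}2D^nM^{-cn/2}\|\varphi\|_2\longrightarrow0.$$

  \medskip\noindent\textit{Conditions (R2) and (R3).} The distribution
  of the labels on $\Theta_0$ tends to the uniform one in probability.
  Fix a class $J$ and sets $P_0,P_1$. By Hoeffding's inequality, the
  probability that
  $$|e_J(P_0,P_1)-e(P_0,P_1)/q|>2|E|/\sqrt D$$
  in $\Theta_0$ is at most $2e^{-8|E|/D}=2e^{-4|V|}$. There are only
  $q2^{|V|}$ choices of $J,P_0,P_1$. So, with probability tending to
  $1$, (R2) and (R3) hold with $\tau=4/\sqrt D\leq M^{-\gamma}$ after
  the deletion of any set of at most $|E|/D$ edges.

  Thus for all large $\ell$ some labelling has all the required
  properties.
\end{proof}

\section{Bounds on norms and chromatic numbers}\label{sec:bounds}

Call a unitary representation \textit{ergodic} if it has no nonzero
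invariant vectors. By property (T), there is $0<\alpha\leq1/2$ such
that $\|\pi(\mu_S)\|\leq|S|^{-\alpha}$ for every ergodic
representation $\pi$ of $\Gamma_0$. This applies in particular to the
regular representation of any infinite quotient. Put
$$c_1=\alpha/4,\qquad\beta=\gamma(c_1)/2,\qquad c_2=\beta/4.$$

Let $U$ be a finite subset and $g$ an element of an infinite quotient
of $\Gamma_0$. Let $k$ be least with $|S|^k\geq|U|$. Define an
alphabet $A'(U,g)$ with two classes, each a copy of $U\times U\times
S^k$. The index $(u,v,s_1,\dots,s_k)$ is assigned $ugv$ in the first
class and $s_1\cdots s_k$ in the second. The size $M$ satisfies
$|U|^3\leq M\leq2|S||U|^3$, and the second class has an averaging
operator of norm at most $|U|^{-\alpha}$ in every ergodic
representation. So there is a constant $m_0$ such that for $|U|\geq
m_0$ we have $M\geq M_0(c_1)$ and the following two statements hold.
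\begin{itemize}
\item[(A)] If
  $\|\lambda(\mu_U)\lambda(g)\lambda(\mu_U)\|\leq8|U|^{-1/2}$, then
  $A'(U,g)$ is $c_1$-thin.
\item[(B)] If $A'(U,g)$ is $M^{-\gamma(c_1)}$-realized, then
  $\|\pi(\mu_U)\pi(g)\pi(\mu_U)\|\leq|U|^{-\beta}$ for every ergodic
  $\pi$.
\end{itemize}
Statement (A) holds because $8|U|^{-\alpha}\leq M^{-c_1}$ for large
$|U|$, and (B) follows from Lemma \ref{connection}(ii).

\begin{theorem}\label{bounds}
  There is an infinite quotient $G$ of $\Gamma_0$, admitting a
  nondiscrete Hausdorff group topology, such that the following hold
  for every infinite $R\subseteq G$.
  \begin{itemize}
  \item[(i)] For all large $m$ there is $Q\subseteq R$ with $|Q|=m$
    such that $\|\pi(\mu_Q)\|\leq3m^{-\beta/3}$ for every ergodic
    representation $\pi$ of $G$.
  \item[(ii)] For every finite nonempty $F\subseteq G$ there is a
    finite $Q\subseteq R$ such that $A(F,Q)$ is $\tau$-realized for
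    some $\tau<|F|^{-4}$.
  \end{itemize}
\end{theorem}

This implies Theorem \ref{main}. Indeed, $G$ inherits property (T)
from $\Gamma_0$. Let $O_0,O_1$ be nonempty open subsets of a minimal
flow $X$. There is a finite $F$ with $FO_0=FO_1=X$. By (ii) and Lemma
\ref{connection}(i), the set $\{g:O_0\cap gO_1=\emptyset\}$ is finite.
Next, suppose that a matrix coefficient of an ergodic representation
does not vanish at infinity. Then on some infinite set $R$ it stays
within $|z|/2$ of a number $z\neq0$, which contradicts (i).

\begin{proof}[Proof of Theorem \ref{bounds}]
  Enumerate the elements of $\Gamma_0$, its finite subsets, the
  alphabets $A(F,Q)$ in $\Gamma_0$, and the finite systems of
  inequations $w_1(x)\neq1,\dots,w_k(x)\neq1$ with coefficients in
  $\Gamma_0$. We construct surjections
  $\Gamma_0\to\Gamma_1\to\cdots$ with $\Gamma_j\in\C$. At stage $j$ we
  also have a finite set $\Phi_j\subseteq\Gamma_j$ and a finite queue
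  of alphabets in $\Gamma_j$. Each alphabet in the queue is marked
  with some $c\in\{c_1,c_2\}$, is $c$-thin, and has size at least
  $M_0(c)$. Initially $\Phi_0$ and the queue are empty. Stage $j$ goes
  as follows.
  \begin{itemize}
  \item[1.] If $j$ is odd and the queue is nonempty, remove its first
    alphabet and let $\R$ be given by Lemma \ref{random}. Otherwise,
    take the first element of $\Gamma_0$ whose image has infinite
    order in $\Gamma_j$. Let $\R$ consist of the power systems of a
    generator of the centralizer of this image. This collection is
    flexible by Lemma \ref{power}.
  \item[2.] Among the first $j$ finite subsets of $\Gamma_0$, take
    those of size at least $m_0$ that map injectively onto scattered
    subsets of $\Gamma_j$. Let $\U_j$ be the family of their images.
    Let $K_j$ be given by Proposition \ref{step} for $\R$ and $\U_j$.
    Enlarge it to contain the images of the first $j$ elements of
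    $\Gamma_0$.
  \item[3.] Append to the queue, with mark $c_1$, all $c_1$-thin
    alphabets $A'(U,g)$ with $U\in\U_j$ and $g\in K_j$. Append the
    image of the $j$-th alphabet $A(F,Q)$, with mark $c_2$, if it is
    $c_2$-thin and has size at least $M_0(c_2)$.
  \item[4.] Enlarge $\Phi_j$ to have at least $j$ elements. If $x=1$
    solves the $j$-th system of inequations in $\Gamma_j$, choose a
    solution $x\neq1$ and add $1$, $x$ and all $w_i(x)$ to $\Phi_j$.
    Such a solution exists: take any nontrivial element in the kernel
    of a quotient by a power system that is injective on
    $\{1,w_1(1),\dots,w_k(1)\}$.
  \item[5.] Let $\Gamma_{j+1}$ be the quotient given by Proposition
    \ref{step} for $\Phi_j$ and the alphabets in the queue. Replace
    $\Phi_j$ and the queue by their images.
  \end{itemize}

  Let $G$ be the direct limit. It is infinite, by step 4. Also by step
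  4, every finite system of inequations over $G$ that is solved by $1$
  has another solution. By Markov's theorem \cite{Markov}, a countable
  group with this property admits a nondiscrete Hausdorff group
  topology. Every alphabet that enters the queue with mark $c$ is
  eventually removed, so it is $M^{-\gamma(c)}$-realized in $G$.

  By step 1, each nontrivial $z\in G$ has a lift of finite order in
  some $\Gamma_j$. By Proposition \ref{step}(b), $C(z)$ is the image
  of the centralizer of this lift. So all nontrivial elements of $G$
  have finite centralizers.

  \begin{claim}
    Let $U\subseteq G$ be scattered with $|U|\geq m_0$. For all but
    finitely many $g\in G$ we have
    $\|\pi(\mu_U)\pi(g)\pi(\mu_U)\|\leq|U|^{-\beta}$ for every ergodic
    representation $\pi$ of $G$.
  \end{claim}
  \begin{proof}
    Lift $U$ bijectively to $\Gamma_0$. The image of this lift in each
    $\Gamma_j$ is scattered, so it belongs to $\U_j$ for all $j\geq
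    j_0$, say. Let $g$ lie outside the image of $K_{j_0}$. Take the
    least $j>j_0$ such that $g$ has a lift $g_j\in K_j$. Then $g_j$ is
    not in the image of $K_{j-1}$. By Proposition \ref{step}(c) at
    stage $j-1$ and by (A), the alphabet $A'(U,g_j)$ is $c_1$-thin in
    $\Gamma_j$. So it enters the queue at stage $j$, and (B) applies
    in $G$.
  \end{proof}

  We now prove (i). Let $U\subseteq G$ be scattered. If $g\notin U$
  and $U\cup\{g\}$ is not scattered, then $u^{-1}g\in C(u^{-1}u')$ for
  some distinct $u,u'\in U$. This holds for only finitely many $g$. So
  we can choose distinct $g_1,g_2,\ldots\in R$ such that each set
  $Q_k=\{g_1,\dots,g_k\}$ is scattered and, for $k\geq m_0$, the
  inequality of the Claim holds for $U=Q_k^{-1}$ and $g=g_{k+1}$.

  Let $\pi$ be ergodic. Put $P_k=\sum_{i\leq k}\pi(g_i)$ and
  $\Lambda_k=\|P_k\|$. Fix $k\geq m_0$ and write $P=P_{k+1}$,
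  $\Lambda=\Lambda_{k+1}$ and $v=\pi(g_{k+1})$. We have
  $\|P_k^*vP_k^*\|\leq k^{2-\beta}$, and therefore
  $$\|P^*vP^*\|\leq k^{2-\beta}+2k+1\leq4k^{2-\beta}.$$
  Suppose that $\Lambda>\Lambda_k$. Take unit vectors $\xi_n$ with
  $\|P\xi_n\|\to\Lambda$ and put $\eta_n=P\xi_n/\Lambda$. Then
  $P^*\eta_n-\Lambda\xi_n\to0$. Hence
  \begin{align*}
    \Lambda=\lim_n\langle P\xi_n,\eta_n\rangle
    &\leq\Lambda_k+\limsup_n|\langle v\xi_n,\eta_n\rangle|\\
    &=\Lambda_k+\Lambda^{-2}\limsup_n|\langle
    P^*vP^*\eta_n,\xi_n\rangle|
    \leq\Lambda_k+4k^{2-\beta}\Lambda^{-2}.
  \end{align*}
  It follows that
  $$\Lambda_{k+1}^3-\Lambda_k^3\leq3\Lambda^2(\Lambda-\Lambda_k)
  \leq12k^{2-\beta},$$
  and the resulting bound is trivial if $\Lambda\leq\Lambda_k$.
  Summing, we get $\Lambda_m^3\leq m_0^3+12m^{3-\beta}$. So
  $\|\pi(\mu_{Q_m})\|\leq3m^{-\beta/3}$ for all large $m$, uniformly
  in $\pi$. This proves (i).

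  For (ii), take $Q$ as in (i) with $m$ large compared to $|F|$. The
  alphabet $A=A(F,Q)$ has size $M=|F|^2m$. Since $G$ is infinite, its
  regular representation is ergodic, and so
  $$\|\lambda(\mu_A)\|\leq3m^{-\beta/3}\leq M^{-c_2}.$$
  For large $m$ we also have $M\geq M_0(c_2)$ and
  $M^{-\gamma(c_2)}<|F|^{-4}$. Lift $F$ and $Q$ bijectively to
  $\Gamma_0$. The lifted alphabet is $c_2$-thin in every $\Gamma_j$,
  so it enters the queue when its turn comes in step 3. Hence $A$ is
  $M^{-\gamma(c_2)}$-realized in $G$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO} C. A. Akemann and P. A. Ostrand, \textit{Computing norms
    in group $C^*$-algebras}, Amer. J. Math. 98 (1976), 1015--1047.

\bibitem{AD} G. Arzhantseva and T. Delzant, \textit{Examples of random
    groups}, preprint, 2008.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette,
  \textit{Kazhdan's property (T)}, Cambridge University Press, 2008.

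\bibitem{Bergelson} V. Bergelson, \textit{Ergodic Ramsey theory---an
    update}, in: Ergodic theory of $\Z^d$ actions, London Math. Soc.
  Lecture Note Ser. 228, Cambridge University Press, 1996, 1--61.

\bibitem{BBFS} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto,
  \textit{Acylindrical actions on projection complexes}, Enseign.
  Math. 65 (2019), 1--32.

\bibitem{BH} M. R. Bridson and A. Haefliger, \textit{Metric spaces of
    non-positive curvature}, Springer, 1999.

\bibitem{CCLTV} R. Cluckers, Y. Cornulier, N. Louvet, R. Tessera and
  A. Valette, \textit{The Howe--Moore property for real and $p$-adic
    groups}, Math. Scand. 109 (2011), 201--224.

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos,
  \textit{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in
  Math. 1441, Springer, 1990.

\bibitem{Dahmani} F. Dahmani, \textit{The normal closure of big Dehn
    twists and plate spinning with rotating families}, Geom. Topol. 22
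  (2018), 4113--4144.

\bibitem{DGO} F. Dahmani, V. Guirardel and D. Osin,
  \textit{Hyperbolically embedded subgroups and rotating families in
    groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245
  (2017), no. 1156.

\bibitem{ES} P. Erd\H os and H. Sachs, \textit{Regul\"are Graphen
    gegebener Taillenweite mit minimaler Knotenzahl}, Wiss. Z.
  Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe 12 (1963),
  251--257.

\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \textit{Sur les
    groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser,
  1990.

\bibitem{Gromov} M. Gromov, \textit{Random walk in random groups},
  Geom. Funct. Anal. 13 (2003), 73--146.

\bibitem{HM} R. E. Howe and C. C. Moore, \textit{Asymptotic properties
    of unitary representations}, J. Funct. Anal. 32 (1979), 72--96.

\bibitem{KOO} A. A. Klyachko, A. Yu. Olshanskii and D. V. Osin,
  \textit{On topologizable and non-topologizable groups}, Topology
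  Appl. 160 (2013), 2104--2120.

\bibitem{KS} I. Kousek and V. Saavedra-Araya, \textit{Uniqueness of a
    topological Furstenberg system}, arXiv:2603.27899.

\bibitem{Kriz} I. K\v{r}\'{\i}\v{z}, \textit{Large independent sets in
    shift-invariant graphs: solution of Bergelson's problem}, Graphs
  Combin. 3 (1987), 145--158.

\bibitem{LWYZ} H. Liu, Z. Wu, N. Yang and S. Zhang, \textit{Chromatic
    thresholds for linear equations and recurrence}, arXiv:2603.05490.

\bibitem{Markov} A. A. Markov, \textit{On unconditionally closed
    sets}, Mat. Sbornik 18 (1946), 3--28.

\bibitem{Olshanskii} A. Yu. Olshanskii, \textit{On residualing
    homomorphisms and $G$-subgroups of hyperbolic groups}, Internat.
  J. Algebra Comput. 3 (1993), 365--409.

\bibitem{OS} D. Osin and D. Sonkin, \textit{Uniform Kazhdan groups},
  preprint, 2006.

\bibitem{Pisier} G. Pisier, \textit{Grothendieck's theorem, past and
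    present}, Bull. Amer. Math. Soc. 49 (2012), 237--323.

\bibitem{Sabok} M. Sabok, \textit{Extreme amenability of abelian $L_0$
    groups}, J. Funct. Anal. 263 (2012), 2978--2992; arXiv:1201.0691.

\bibitem{Schmidt} K. Schmidt, \textit{Asymptotic properties of unitary
    representations and mixing}, Proc. London Math. Soc. 48 (1984),
  445--460.

\bibitem{Silberman} L. Silberman, \textit{Addendum to ``Random walk in
    random groups'' by M. Gromov}, Geom. Funct. Anal. 13 (2003),
  147--177.

\end{thebibliography}

\end{document}
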